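\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}
\def\bP{\mathbb P}\def\bA{\mathbb A}\def\bF{\mathbb F}\def\bQ{\mathbb Q}\def\bZ{\mathbb Z}
\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cH{\mathcal H}\def\cL{\mathcal L}
\DeclareMathOperator{\Mor}{Mor}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gl}{gl}\DeclareMathOperator{\spe}{sp}

\title{Manin's Conjecture for prime Fano threefolds over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth Fano threefold of Picard rank $1$ over a finite field $\bF_q$ of large characteristic, containing no cone of lines. We prove Manin's asymptotic formula, with a power saving, for the $\bF_q(t)$-points of $X$ outside a thin set, and we show that these points equidistribute. This covers threefolds of index $1$, such as quartics. The main tool is a homological form of Movable Bend-and-Break.
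\end{abstract}

\maketitle

\section{Introduction}

Batyrev's heuristic for Manin's Conjecture over $\bF_q(t)$ assigns about $q^{\dim M}$ points to each component $M$ of $\Mor(\bP^1,X)$. For complex Fano threefolds these components are well understood (\cite{BLRT}, \cite{BJ}). However, knowing the components does not count points: for fixed $q$ the Lang--Weil error swamps the main term as the degree grows. In this paper we obtain the count in Picard rank $1$.

Degrees are always anticanonical, so lines and conics are rational curves of degree $1$ and $2$. We say that $X$ has \emph{no cone of lines} if each point lies on finitely many lines. This is automatic in $15$ of the $17$ families of Picard rank $1$ (Section \ref{s:ex}). We write $\iota$ for the index. A point of $X(\bF_q(t))$ of height $q^d$ is a map $f:\bP^1\to X$ of degree $d$.

\begin{theo}\label{t:main}
Let $\mathcal X\to S$ be a smooth projective family over a scheme of finite type over $\bZ$. Suppose that its geometric fibers of characteristic $0$ are Fano threefolds of Picard rank $1$ with no cone of lines. There are constants $p_0,\delta>0$ with the following property.

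Let $X$ be a fiber over a finite field $\bF_q$ of characteristic at least $p_0$. Then there are a thin set $\mathcal Z\subset X(\bF_q(t))$ and a positive constant $c=1+O(q^{-1/2})$ such that, for $d\in\iota\bZ$,
\[
\#\{f\notin\mathcal Z:\deg f=d\}=c\,q^{d+3}+O_q(q^{(1-\delta)d}).
\]
More precisely, for every effective divisor $A\subset\bP^1_{\bF_q}$ and every $\gamma\in X(A)$,
\[
\#\{f\notin\mathcal Z:\deg f=d,\ f|_A=\gamma\}=\frac{c\,q^{d+3}}{\#X(A)}+O_{q,A}(q^{(1-\delta)d}).
\]
\end{theo}

The second formula is equidistribution for the Tamagawa measure. In particular $X$ satisfies weak approximation over $\bF_q(t)$. Peyre's constant is also $1+O(q^{-1/2})$, but we do not prove that it equals $c$.

\subsection{Accumulating curves}
Over a small open set $U\subset X$, the pointed conics form a finite \'etale cover $\mathcal C\to U$, which is empty if $\iota\geq3$. We call $f$ \emph{exceptional} if it maps into $Z=X\setminus U$, or if geometrically it lifts to a rational map $\bP^1\dashrightarrow\mathcal C$. The set $\mathcal Z$ consists of the exceptional maps. Let $\mu(f)$ be the least degree of a summand of $f^*T_X$.

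\begin{theo}\label{t:dich}
Fix $\theta>0$. For suitable $U$, $p_0$ and $\delta>0$ the following holds for $d\gg0$. Let $f$ be the generic member of an irreducible family of degree $d$ maps of dimension at least $(1-\delta)d$. Then either
\begin{itemize}
\item $f$ is exceptional and $\mu(f)<d/10$, or
\item $f$ is not exceptional and $\mu(f)\geq(1/3-\theta)d$.
\end{itemize}
\end{theo}

The difficulty is that $p_0$ must not depend on $d$.

\subsection{Homological stability}
Theorem \ref{t:dich} reduces the count to the smooth varieties
\[
M^\flat_d(\gamma)=\{f:\deg f=d,\ f|_A=\gamma,\ \mu(f)\geq d/5\}.
\]

\begin{theo}\label{t:stab}
There is an $\epsilon>0$ with the following property. Suppose that $A$ has a reduced point, that $d\in\iota\bZ$ is large in terms of $\deg A$, and that $i\leq\epsilon d$. Then the $\ell$-adic homology groups $H_i(M^\flat_d(\gamma))$ form a geometrically constant sheaf on $\Mor(A,X)$, and this sheaf is independent of $d$.
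\end{theo}

To prove this we fix almost as many general points on the curve as possible, and then let two further points collide. In the lowest homological degree where stability could fail, only the breaking off of a very free curve of degree $4$, $5$ or $6$ matters. We show that gluing such a curve acts nilpotently on the obstruction to stability.

\subsection{Comparison to previous work}
Over global function fields, asymptotic formulas are known for flag varieties \cite{Pey}, toric varieties \cite{Bou}, and hypersurfaces in many variables (for example \cite{BV}). Versions of the conjecture are proved for quartic del Pezzo surfaces in \cite{DLTT} and \cite{Tan}. See \cite{LT} for a survey. We know of no earlier asymptotic formula for a Fano threefold of Picard rank $1$ and index $1$. Two accumulating phenomena meet in this case: covers of lines have excess dimension, and covers of conics pass through general points.

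The route from homological stability to point counts is that of \cite{EVW} and \cite{DLTT}. Controlling a degeneration by imposing many general points is the idea behind Movable Bend-and-Break in \cite{BLRT}, and bubbles at many prescribed points are produced in \cite{JLR}. In characteristic $0$, results in the spirit of Theorem \ref{t:dich} appear in \cite{LRT}. Over $\mathbb C$, Beraldo \cite{Ber} identifies the limit of the spaces of based rational curves under gluing, without a stable range. The use of multiple covers as stabilizing curves, and the sliding of a bubble along a curve, both appear there. Lemma \ref{l:local} adapts Drinfeld's model of arc spaces \cite{Dri}.

\section{Preliminaries}

\subsection{Conventions}
By Noetherian induction we may assume that $S$ is integral with generic point of characteristic $0$, and we may shrink $S$. A constructible statement about curves of bounded degree then passes from the geometric generic fiber to $X$. We spread out in this way, and shrink $U$, only finitely many times. Constants $C$ and the meaning of $d\gg0$ do not depend on the fiber.

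Until Section \ref{s:manin} we work over a large algebraically closed extension $\Omega$ of $\overline\bF_p$. We write $\td(u\mid v)$ for the transcendence degree of $\overline\bF_p(u,v)$ over $\overline\bF_p(v)$. A \emph{generic $k$-tuple} is a point $(a,x)$ of $(\bP^1\times X)^k$ with $\td(a,x)=4k$.

\subsection{Classification results}
For a subvariety $Y$, let $a(Y)$ be the least real $a$ such that $K-aK_X$ is pseudo-effective on a resolution of $Y$.

\begin{theo}\label{t:class}
Let $X$ be a smooth Fano threefold of Picard rank $1$ in characteristic $0$.
\begin{enumerate}
\item \cite[Theorem 4.1, Lemmas 4.5 and 4.6]{BLRT} A surface with $a(Y)>1$ is the birational image of a $\bP^1$-bundle whose fibers are lines and on which $K-2K_X$ has Iitaka dimension $1$. Conics move in dimension at most $2$.
\item \cite[Section 5.3]{BLRT} If $Y\to X$ is a generically finite cover of degree at least $2$, with $Y$ smooth and projective, then its ramification divisor has Iitaka dimension at least $1$.
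\item \cite[Section 1]{BJ} For $4\leq b\in\iota\bZ$, the very free maps of degree $b$ form a nonempty irreducible variety $B_b$. The general fiber of the evaluation map $B_b\to X$ is irreducible. Every other component of free maps of degree $b$ parametrizes covers of conics.
\end{enumerate}
\end{theo}

By \cite[IV.3.9]{Kol} and gluing, for every large $\beta\in\iota\bZ$ the evaluation map $B_\beta\to X\times X$ at two points is surjective. We spread this out for two consecutive values of $\beta$, and we spread out (3) in bounded degree. Two points are \emph{joined in degree $b$} if they lie on a genus $0$ stable map of degree $b$.

\begin{lemm}\label{l:low}
Given $D\geq 6$, we can choose $U$ and $p_0$ so that the following hold.
\begin{enumerate}
\item A map $f$ of degree at most $D$ which meets $U$ is free. If it passes through a generic $k$-tuple, then $\mu(f)\geq k-1$.
\item For $y\in X$ and $b\geq1$, the points of $U$ joined to $y$ in degree $b$ form a set of dimension at most $b-1$. This set is empty if $b=1$.
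\item Let $(x',x'')\in X^2$ be generic and let $b\leq6$. There is a closed set $Y_b\subset X$ of dimension at most $b-4$ such that, for $y\notin Y_b$, every three-pointed stable map of degree $b$ with values $y,x',x''$ has smooth domain and is very free.
\item If an irreducible surface meets $U$, then its general point lies on at most one conic in the surface, and two general points are not joined in degree $3$ inside the surface.
\end{enumerate}
\end{lemm}

\begin{proof}
We may work in characteristic $0$, where (1) is generic smoothness.

For (2) only $b\leq3$ matters. No line meets $U$. The free conics through $y$ are finite in number, and the free cubics through $y$ move in dimension at most $1$. So do the free conics meeting one of the finitely many lines through $y$.

For (3), take such a stable map and a minimal chain $\Gamma$ of image curves joining $x'$ to $x''$. Let $b_1$ be its degree. If $\Gamma$ is irreducible, then $\td(\Gamma,x',x'')\leq b_1+2$. Otherwise its end curves are free, and its middle part has degree at most $2$ and moves in dimension at most its degree. Meeting a given curve is a nontrivial condition on a free curve, so $\td(\Gamma,x',x'')\leq b_1+1$. In either case $b_1\geq4$. Hence $y$ lies on $\Gamma$, in $Z$, or on a free conic meeting $\Gamma$, and $\td(y\mid\Gamma)\leq2$. This improves to $1$ if $b=b_1$. It also improves to $1$ if $b=b_1+1$ and $\Gamma$ is irreducible, because then $\Gamma$ meets finitely many lines. Thus $\td(y,x',x'')\leq b+2$, unless the map is birational onto an irreducible $\Gamma$ and $y$ is generic on $\Gamma$. This proves (3).

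A surface violating (4) is swept out by curves of degree $3$, or by chains of two conics, through one of its points. Such surfaces therefore form a bounded family, and it suffices to show that no one-parameter family of them covers $X$. Suppose otherwise. Since finitely many conics pass through a general point, the degree $3$ curves are irreducible. On a resolution $Y$ of a general member they satisfy $-K_Y\cdot\Gamma\geq3$, while the conics satisfy $-K_Y\cdot\Gamma\geq2$. Smooth on $Y$ a union of two such cubics, or of two distinct such conics. As $Y$ varies, we get a dominant family of curves of degree $b\in\{4,6\}$ and dimension at least $b$. It fills out a component whose members are neither very free nor covers of conics. This contradicts Theorem \ref{t:class}(3).
\end{proof}

\subsection{Graphs and quasimaps}
Embed $X\subset\bP^N$ by $|-mK_X|$. Let $Q_d$ be the projective scheme of \emph{quasimaps}: nonzero tuples $F$ of binary forms of degree $md$, up to scalar, satisfying the equations of $X$. A \emph{graph} of degree $d$ is a genus $0$ stable map to $\bP^1\times X$ of bidegree $(1,d)$. It consists of a \emph{main component} $g:\bP^1\to X$ and of trees, called \emph{bubbles}, of degree $b_z$ over points $z\in\bP^1$. Its \emph{defect} is $b=\sum b_z$. Its quasimap is $g$ multiplied by a form with divisor $\sum mb_zz$. This defines a proper map from graphs to $Q_d$.

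If $f$ specializes to a stable map with components $g_v$, then semicontinuity gives
\begin{equation}\label{e:semi}
\mu(f)\geq\textstyle\sum_v\mu(g_v).
\end{equation}
Also $\mu(g)\geq-C\deg g$ for every $g$, since a twist of $T_X$ is globally generated.

\section{Curves through generic points}

We first bound the dimension of arbitrary families, uniformly in the degree.

\begin{lemm}\label{l:dim}
Let $\eta>0$, and let $Y$ be $X$ or a surface spread out from characteristic $0$ with $a(Y)\leq1$. For $p_0$ large there is a dense open $Y^\circ\subset Y$ such that every $f:\bP^1\to Y$ meeting $Y^\circ$ satisfies $\td(f)\leq(1+\eta)\deg f+3$.
\end{lemm}

\begin{proof}
Choose $D$ with $\eta D\geq4$. Let $n(d)$ be the maximum, over $y\in Y^\circ$, of the dimension of the space of degree $d$ maps with $f(0)=y$. In characteristic $0$ choose $Y^\circ$ so that curves of degree at most $2D$ meeting it are free on a resolution. Then nonconstant curves meeting $Y^\circ$ have degree at least $2$, and $n(d)\leq d$ for $d\leq2D$. Spread this out. It suffices to prove that $n(d)\leq(1+\eta)d-4$ for $d\geq D$, and we use induction.

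Let $d>2D$ and write $d=d_1+d_2$ with $d_1,d_2\geq D$. In each component of the space of based maps, a general member has $f(\infty)\in Y^\circ$. Write $F=\sum c_jt^j$ with vector coefficients. Fixing $c_0$ and $c_{md}$ gives a family of dimension at least $n(d)-4$. Give $c_j$ the weight $w_j=\min(j/d_1,(md-j)/d_2)$, and take the flat limit of the closure of this family under $c_j\mapsto\lambda^{w_j}c_j$ as $\lambda\to0$. The variable coefficients have positive weight, so the limit is nonempty and has the same dimension.

Let $(c_j)$ be a point of the limit. Then $F_1=\sum_{j\leq md_1}c_jt^j$ is a limit of maps $F(\lambda^{1/d_1}t)$, so it comes from a graph. Its main component $g$ is based at $y$. A bubble over a point $z$ with $g(z)\in Y^\circ$ has degree at least $2$, and given $g$ there are finitely many other $z$. Hence $F_1$ moves in dimension at most
\[
\max_{d'\leq d_1}\bigl(n(d')+(d_1-d')/2\bigr)\leq(1+\eta)d_1-4.
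\]
The same holds for the coefficients with $j\geq md_1$. Therefore $n(d)-4\leq(1+\eta)d-8$.
\end{proof}

When applying the lemma to $X$, we shrink $U$ into $X^\circ$. The next lemma shows that enough generic points keep the main component out of $Z$.

\begin{lemm}\label{l:main}
There is a $\theta_0>0$, independent of $U$, with the following property for $d\gg0$. Suppose that a graph of degree at most $d$ passes through a generic $k$-tuple $(a,x)$, where $3k\geq(1-\theta_0)d$. Let $F,g,b$ be its quasimap, main component and defect. Then $g$ meets $U$, and
\begin{equation}\label{e:main}
3k+\td(F\mid a,x)\leq\td(g)+\tfrac34b.
\end{equation}
\end{lemm}

\begin{proof}
Suppose that $g$ maps into $Z$. Then each $a_j$ carries a bubble of degree at least $2$. Let $k_2,k_3,k_4$ count those of degree $2$, $3$, and at least $4$. Lemma \ref{l:low}(2) gives $3k\leq\td(g)+k_2+2k_3+3k_4$. Hence
\[
2k_2+k_3\leq\td(g),\qquad \deg g\leq\theta_0d+k_2-k_4.
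\]
Trivially $\td(g)\leq C_0(\deg g+1)$ with $C_0=m(N+1)$. For $\theta_0=1/(100C_0)$ it follows that $k_2\geq d/(5C_0)$.

The values $g(a_j)$ at the $k_2$ conic bubbles have joint transcendence degree at least $2k_2$ over $a$. So they are independent generic points of a surface $Y\subset Z$ which contains $g$. If $a(Y)\leq1$, Lemma \ref{l:dim} gives $2k_2\leq\frac32(\theta_0d+k_2)+3$. Otherwise $g$ lifts to the $\bP^1$-bundle of Theorem \ref{t:class}(1), whose base must be rational. Let $\nu$ be the degree of $g$ over the base, so that $k_2\leq2\nu+1$. On this Hirzebruch surface $g$ is free, and $K-2K_X$ is a positive multiple of the fiber. Thus
\[
2k_2\leq\td(g)\leq2(\theta_0d+k_2)-\nu+2.
\]
In both cases $k_2\leq4\theta_0d+6$, a contradiction.

So $g$ meets $U$. Given $g$ and $a$, a bubble of degree $b_j$ over $a_j$ lets $x_j$ move in dimension at most $\min(b_j-1,3)\leq\frac34b_j$. The position of any other bubble can move only if it is attached in $U$, and then its degree is at least $2$. This gives \eqref{e:main}.
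\end{proof}

The following lemma substitutes for generic smoothness.

\begin{lemm}\label{l:sep}
For each small $\theta>0$, the following holds if $p_0$ and $d$ are large. If a map $f$ of degree $d$ passes through a generic $k$-tuple with $3k\geq(1-\theta^2)d$, then $\mu(f)\geq(1/3-C\theta)d$. Here $C$ is independent of $\theta$.
\end{lemm}

\begin{proof}
Fix a large $r\geq\theta^{-2}$, and group the points into $\lfloor k/r\rfloor$ clusters of size $r$. We may take their positions to be $c_i+\lambda a_{ij}$, with $c,a,\lambda$ and the values in $X$ all independent. Let $\lambda\to0$. The limit contains disjoint graphs $\Gamma_i$, with coordinates $(t-c_i)/\lambda$, each passing through a generic $r$-tuple. Let $d_i$ be the degree of $\Gamma_i$.

Apply Lemma \ref{l:main}, and Lemma \ref{l:dim} with $\eta=\theta^2$. They give $d_i\geq3r(1-2\theta^2)$. Since $\sum d_i\leq d$, the graphs with $d_i>3r(1+\theta)$ have total degree at most $C\theta d$. By the same lemmas, each remaining $\Gamma_i$ has defect at most $C\theta r$. Its main component $g_i$ therefore passes through all but $C\theta r$ of the $r$ points, and Lemma \ref{l:low}(1) gives $\mu(g_i)\geq(1/3-C\theta)d_i$. The components of the limit other than these $g_i$ have total degree at most $C\theta d$. Now use \eqref{e:semi}.
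\end{proof}

\section{Accumulating curves}

\subsection{Exceptional maps}
Every geometric component of $\mathcal C$ has degree at least $2$ over $U$. Otherwise a general conic would miss a divisor swept out by other conics, which is impossible in Picard rank $1$. A geometric lift of a point of $U(\bF_q(t))$ is defined over a constant extension of bounded degree. So $\mathcal Z$ is thin, by the Weil restriction argument of \cite[Proposition 3.2.1]{Ser}.

\begin{lemm}\label{l:exc}
If $f$ is exceptional and $\mu(f)>0$, then $\td(f)\leq\deg f+3-\mu(f)/C$.
\end{lemm}

\begin{proof}
Evaluation at $\mu(f)+1$ points is smooth at $f$. This settles the case of maps into $Z$.

Otherwise $f$ lifts to a map $\tilde f$ to a smooth projective model $Y$ of a component of $\mathcal C$. Let $R$ be the ramification divisor. By Theorem \ref{t:class}(2) we can choose $Y$ with a surjection $\pi:Y\to\bP^1$ such that $nR-\pi^*\mathcal O(1)$ is effective for some $n$. Shrink $U$ so that $\pi$ is smooth over $U$ and these effective divisors lie over $Z$.

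The subsheaf $\tilde f^*T_Y\subset f^*T_X$ has colength $r=R\cdot\tilde f$. The kernel of $d\pi$ in it has rank $2$ and degree at least $\deg f-(2n+1)r$. Hence $\mu(f)\leq(2n+1)r$. Sections of $f^*T_X$ surject onto any quotient of length at most $\mu(f)$. So $\td(f)\leq h^0(\tilde f^*T_Y)\leq\deg f+3-\min(r,\mu(f))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dich}]
Lemma \ref{l:exc} handles exceptional $f$, so suppose $f$ is not exceptional. Choose $a_1,a_2,\ldots$ independent over $f$, and put $x_j=f(a_j)$ and $\rho(k)=\td(x_1,\ldots,x_k\mid a)$. The increments of $\rho$ are nonincreasing. Let $k_1\leq k_2\leq k_3$ count the increments which are at least $3$, $2$, $1$ respectively, so that $k_1+k_2+k_3=\td(f)$. By Lemma \ref{l:sep}, after renaming $\theta$, it suffices to prove $3k_1\geq(1-\theta)d$. We assume the contrary, with $\delta=\theta/4000$.

\textbf{Step 1: a subvariety containing the curves.}
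We have $k_3-k_1\geq\theta d/3$. Put $n_0=\lfloor\theta d/100\rfloor$. Set $(r,n)=(1,n_0)$ if $k_3-k_2>4n_0$, and $(r,n)=(2,5n_0)$ otherwise. Let $k$ be maximal with $\td(f)-\rho(k)\geq n$. Then the increments of $\rho$ equal $r$ between $k-3n$ and $k+1$. Since $\rho(k)\leq k_1+2k$, we also have $k>d/3$.

For $I\subset\{1,\ldots,k\}$ with $|I|\geq k-2n$, let $Y\subset\bP^1\times X$ be the locus of $(t,f(t))$ over the algebraic closure of the field of $(a_I,x_I)$. These loci all have relative dimension $r$, and they shrink as $I$ grows. So $Y$ is independent of $I$. For $j\notin I$, the point $(a_j,x_j)$ is generic in $Y$ over that field. The geometric generic fiber $Y_t$ is irreducible.

Suppose that $Y_t$ is covered by conics. Then exactly one of them passes through $f(t)$, by Lemma \ref{l:low}(4) when $r=2$. This conic is Galois invariant and $\mathcal C\to U$ is \'etale, so $f$ is exceptional. Hence $Y_t$ is not covered by conics.

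\textbf{Step 2: breaking.}
The locus of $f$ over $(a_j,x_j)_{j\leq k}$ has dimension at least $n$. On its closure in $Q_d$, each condition $F(a_j)=0$ is a single linear equation. So there is a graph in $Y$ through the $k$ points, with bubbles over a set $J$ of at least $n$ of them. By Step 1 these have degrees $b_j\geq3$. Since $k>d/3$, the complement $I$ of $J$ is nonempty, so the main component $g$ meets $U$. We have
\[
k+\rho(k)\leq\td(g)+|I|+\sum_{j\in J}\td(a_j,x_j\mid g,a_I).
\]
Lemma \ref{l:dim} with $\eta=\delta$ now yields
\[
\sum_{j\in J}\bigl(b_j+1-\td(a_j,x_j\mid g,a_I)\bigr)\leq n+2\delta d+4<2n.
\]
Each term is at least $1$ by Lemma \ref{l:low}(2). Thus $|J|<2n$ and some term equals $1$. In particular $Y$ is algebraic over $(g,a_I)$. For that term we must then have $b_j=3$ and $r=2$, with $(a_j,x_j)$ generic in $Y$ over $(g,a_I)$. By properness, every point of every fiber $Y_t$ is joined to $g(t)$ in degree $3$ inside $Y_t$. Taking $t=a_i$ with $i\in I$ contradicts Lemma \ref{l:low}(4).
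\end{proof}

\subsection{Anchors}
Fix a small $\eta<\theta_0/2$ such that Lemma \ref{l:sep} gives $\mu(f)\geq d/4$ whenever $3k\geq(1-2\eta)d$. Then fix $\epsilon_0>0$ much smaller than $\eta$. For $d_0\gg0$ put $k=\lfloor(1-\eta)d_0/3\rfloor$. An \emph{anchor} is a $k$-tuple $(a,x)$ with $a$ generic and $\td(x\mid a)\geq3k-\epsilon_0d_0$. We call the quasimap of a graph \emph{flexible} if
\[
b\leq40\epsilon_0d_0\qquad\text{and}\qquad\mu(g)\geq k+\eta d_0/6.
\]

\begin{prop}\label{p:anchor}
Let $|d-d_0|\leq\epsilon_0d_0$. The quasimaps of degree $d$ graphs through a fixed anchor which are not flexible form a set of dimension less than $d-3k-5\epsilon_0d_0$.
\end{prop}

\begin{proof}
Suppose $\td(F\mid a,x)\geq d-3k-5\epsilon_0d_0$. Discarding at most $\epsilon_0d_0$ points of the anchor leaves a generic tuple. So \eqref{e:main} gives $\td(g)+\frac34b\geq d-8\epsilon_0d_0$. Lemma \ref{l:dim}, with $\epsilon_0$ in place of $\eta$, then gives $b\leq40\epsilon_0d_0$. Hence $g$ passes through a generic tuple of size at least $k-41\epsilon_0d_0$, and $\mu(g)\geq\frac14\deg g$. Moreover $\td(g)\geq\deg g-8\epsilon_0d_0$. If $\epsilon_0$ is small enough, Theorem \ref{t:dich} with $\theta=\eta/8$ applies to $g$ and shows that $F$ is flexible.
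\end{proof}

\section{Gluing}

\subsection{Homology}
For $M$ smooth of pure dimension $n$, put $H_i(M)=H_c^{2n-i}(M,\bQ_\ell(n))$. This is dual to $H^i(M)$, so it is covariant. It is unchanged by removing a closed set of codimension greater than $i+1$. For a smooth morphism $\cN\to T$, the groups $H_i(\cN_t)$ are the stalks of a constructible sheaf $\cH_i$. We obtain specialization maps from the homology of a fiber to that of a more general fiber. They are transitive and commute with $T$-morphisms.

A \emph{constraint} is a morphism $\gamma:A\to X$ from an effective divisor on $\bP^1$. Let $M_d(\gamma)$ be the variety of degree $d$ maps with $f|_A=\gamma$ and $H^1(f^*T_X(-A))=0$. It is smooth of dimension $d+3-3\deg A$.

Let $\cP\to T$ be a family of nodal genus $0$ curves over a normal variety, with a contraction $c:\cP\to\bP^1$ which is an isomorphism on general fibers. Suppose that $A$ extends to a flat family of subschemes $\xi\subset\cP$. The maps $F:\cP_t\to X$ with $F|_\xi=\gamma\circ c$ and $H^1(F^*T_X\otimes I_\xi)=0$ form a smooth family $\cN\to T$. Over a dense open set it is constant with fiber $M_d(\gamma)$. Since $T$ is normal, we get a morphism $\gl$ from $\cH_i$ to the constant sheaf $H_i(M_d(\gamma))$. Consequently:
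\begin{itemize}
\item $\gl$ can be computed by smoothing one node at a time;
\item all members of a connected family of morphisms $M\to\cN_t$ induce the same map $H_i(M)\to H_i(M_d(\gamma))$.
\end{itemize}

\subsection{Stabilization}
Suppose that $0\in A$ has multiplicity at most $\kappa$. Choose $h\in B_\beta$ with $h(0)=\gamma(0)$, and put
\[
G(z)=h\bigl(z(z-1)^\kappa\bigr),\qquad e=\deg G=(\kappa+1)\beta.
\]
Let $\cP$ be the blow-up of $\bP^1\times\bA^1_s$ at $(0,0)$. Give the exceptional curve a coordinate $z$ such that the node is $z=0$ and the section $0$ passes through $z=1$. Attaching $G$ embeds $M=M_d(\gamma)$ in the special fiber $\cN_0$. So we obtain
\[
\sigma:H_i(M)\to H_i(M^+),\qquad M^+=M_{d+e}(\gamma).
\]

We need relative groups for $\sigma$ which behave well in families. Shrink $\cN_0$ so that $M$ is closed, blow up $M$ in $\cN$, and delete the strict transform of $\cN_0$. The result $\widetilde\cN$ is smooth over $\bA^1$, say of relative dimension $n$. It is constant with fiber $M^+$ over $s\neq0$, and its special fiber is an affine bundle over $M$. Let $\cL=Rj_*\bQ_\ell$, where $j:\bA^1\setminus\{1\}\to\bA^1$ is the inclusion. Define
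\[
E_i(M)=H_c^{2n+1-i}(\widetilde\cN,s^*\cL(n)).
\]
Since $R\Gamma_c(\bA^1,\cL)=0$, separating the fiber $s=0$ gives an exact sequence
\begin{equation}\label{e:les}
H_i(M)\xrightarrow{\sigma}H_i(M^+)\to E_i(M)\to H_{i-1}(M)\xrightarrow{\sigma}H_{i-1}(M^+).
\end{equation}
We abbreviate $E_i(M_d(\gamma))$ to $E_i(d,\gamma)$.

The construction applies equally when the maps carry bubbles or other data away from $0$, and it is functorial for operations away from $0$. When such data vary over a base $T$, the groups $E_i$ are the stalk cohomology of a constructible complex on $T$. In particular, gluing away from $0$ acts on the sequence \eqref{e:les}.

\begin{lemm}\label{l:coinv}
Let $M\to T$ be such a family, smooth over a smooth irreducible base. Suppose that $E_j(M_t)=0$ for all $t$ and all $j<i$. Then $E_i(M)$ is the group of monodromy coinvariants of $E_i$ of the geometric generic fiber. It is unchanged by a smooth base change $T'\to T$ with $T'$ irreducible and with geometrically irreducible generic fiber.
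\end{lemm}

\begin{proof}
In the Leray spectral sequence, $E_i(M)$ is the top compactly supported cohomology of $T$ with coefficients in the sheaf $E_i(M_t)$. This gives the first claim. For the second, $T'\to T$ is surjective on fundamental groups of dense open sets.
\end{proof}

\subsection{Gluing at a generic point}
Let $B$ and $B'$ be components of the very free locus whose evaluation maps have geometrically irreducible generic fiber. The smoothings of the chains in $B\times_XB'$ lie in one component $B*B'$. It has the same property, since these smoothings single out a Galois invariant component of its generic fiber. In bounded degree $B_b*B_{b'}=B_{b+b'}$.

Let $a\in\bP^1$ be generic over $\gamma$ and $h$, and form $M\times_XB$ using evaluation at $a$. Assume, in all degrees $d$ that occur, that Lemma \ref{l:coinv} applies to the evaluation $M_d(\gamma)\to X$ at $a$, after removing a set of codimension greater than $i+1$. Then the projection $p:E_i(M\times_XB)\to E_i(M)$ is bijective. Gluing at $a$ defines
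\[
\Theta_B=\gl\circ p^{-1}:E_i(d,\gamma)\to E_i(d+\deg B,\gamma).
\]

\begin{prop}\label{p:nil}
We have $\Theta_{B'}\Theta_B=\Theta_{B*B'}$. If $B$ is the $(\kappa+1)$-fold product of $B_\beta$, then $\Theta_B^2=0$.
\end{prop}

\begin{proof}
By Lemma \ref{l:coinv}, $E_i(M\times_XB\times_XB')=E_i(M)$. Smoothing the two nodes in the two possible orders gives the first formula.

Now let $B$ be the stated product. It contains $h\circ\psi$ for every $\psi:\bP^1\to\bP^1$ of degree $\kappa+1$, because such covers degenerate to chains of copies of $h$. Put $G_0=h(z^{\kappa+1})$. As the attaching point varies, the spaces $M\times_XB$ form a smooth family, and its fiber at $0$ contains $M\times\{G_0\}$. Specialization gives a map $\spe:H_*(M)\to H_*(M\times_XB)$ with $p\circ\spe=1$. We claim that
\begin{equation}\label{e:claims}
\gl\circ\spe=\sigma,\qquad \spe(\ker\sigma)\subset\ker\sigma.
\end{equation}
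Grant this. By \eqref{e:les}, $E_i$ is an extension of a kernel of $\sigma$ by a cokernel of $\sigma$. The map $p$ is bijective on $E_i$ and surjective on the cokernels, so it is bijective on both pieces. On both, $p^{-1}$ is computed by $\spe$. Thus $\Theta_B$ acts on both as $\sigma$, that is, as zero. Hence $\Theta_B^2=0$.

For the first claim, blow up $\bP^1\times\bA^2_{a,s}$ along $\{t=a,\ s=0\}$, and use $z=s/(t-a)$ as the coordinate on the bubble. Work near the origin of $\bA^2$. Blow up the origin, and then pass to the normalized modification $T$ on which $A$ extends flatly. On the fiber of $T$ over the origin, $u=-s/a$ is the position of the section $0$ on the bubble. The second modification only takes place over $u=0$, so the part $u\neq\infty$ of this fiber is connected. Over it, attach the bubble $h(z(z-u)^\kappa)$ to each $f\in M$.

These maps lie in $\cN$. This is clear for $u\neq0$. For $u=0$, the relevant part of $\xi$ has length at most $\kappa$ and is supported at the node, so our map agrees with $f\circ c$ on it. The obstruction group is a quotient of
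\[
H^1(f^*T_X(-A))\oplus H^1(G_0^*T_X(-\kappa))=0.
\]
At $u=1$ this connected family gives $\sigma$. On the strict transform of $\{s=0\}$ it gives $\gl\circ\spe$. Indeed, $\spe$ factors through the family of bubbles which are constant modulo $z^{\kappa+1}$. That family is smooth over $X$ near $G_0$, and it maps to $\cN$ along the strict transform.

For the second claim, take as base the surface $\cP$ used to define $\sigma$. Over $v\in\cP_s$ consider the pairs $(F,G')\in\cN_s\times B$ with $G'(0)=F(v)$. This is a smooth family. For $v$ on the bubble and $\psi$ with $\psi(0)=v(v-1)^\kappa$, we map $M$ into the fiber by $f\mapsto(f\cup G,h\circ\psi)$. The pairs $(v,\psi)$ form a connected variety. So a class $\zeta\in H_*(M)$ defines a section, over this variety, of the pullback of $j_*j^*\cH_*$. Here $j$ includes a dense open set of $\cP$ on which $\cH_*$ is lisse. The specialization maps of $j_*j^*\cH_*$ are injective, so the section vanishes everywhere if it vanishes somewhere. Take $\psi=z^{\kappa+1}$. At $v=1$ the section vanishes if $\sigma\zeta=0$, as we see by first moving along the section $0$. At the node it equals $\sigma(\spe\zeta)$, as we see by first moving along the main component. This proves \eqref{e:claims}.
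\end{proof}

\section{Homological Bend-and-Break}

\subsection{Local structure}
We first show that the singularities of $Q_d$ at a sufficiently free quasimap are a product of contributions from its zeros. Write $A_z$ for the part of $A$ at $z$.

\begin{lemm}\label{l:local}
Let $F$ be the quasimap of a graph with bubbles over the set $\Sigma$. Suppose that
\[
\mu(g)\geq\deg A+C\sum_{z\in\Sigma}(b_z+\deg A_z).
\]
Then an \'etale neighborhood of $F$ in $Q_d$ has a smooth map to $\Mor(A\setminus\Sigma,X)\times\prod_{z\in\Sigma}\Lambda_z$, with $\Lambda_z$ of finite type, such that:
\begin{enumerate}
\item the condition of having no zero near $z$ and a given restriction to $A_z$ is pulled back from $\Lambda_z$;
\item $\Lambda_z$ depends only on $z$, $b_z$, $A_z$ and one of finitely many charts containing $g(z)$;
\item along the locus where the zero at $z$ persists, the map to $\Lambda_z$ factors through the jet of $g$ at $z$ of order $C(b_z+\deg A_z)$.
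\end{enumerate}
The divisors $A_z$ may also vary with a parameter.
\end{lemm}

\begin{proof}
A chart consists of homogeneous coordinates $(X_0,u,v)$, with $3$ coordinates $u$ and $N-3$ coordinates $v$, together with $N-3$ equations $P$ of $X$. We require that $X_0$ and $\Delta=\det(\partial P/\partial v)$ do not vanish at $g(z)$. \'Etale locally on $Q_d$, the polynomials $F_0$ and $\Delta(F)$ factor as monic polynomials $w$ and $r$, with roots near $z$, times units. Divide $F$ by a unit so that $F_0=w$. Let $\varpi$ be the product of $w$, $r$ and the monic equation of $A_z$.

Let $\Lambda_z$ parametrize the tuples $(w,\ r,\ u\bmod r\varpi^2,\ v\bmod\varpi^2)$ for which $\Delta$ is $r$ times a unit and
\[
\operatorname{adj}(\partial P/\partial v)\cdot P\equiv0\pmod{r\varpi^2}.
\]
This congruence implies $P\equiv0\pmod{\varpi^2}$, so by Taylor's formula it does not depend on the lift of $v$. Properties (1)--(3) are immediate.

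To prove smoothness, take a small extension of Artin rings with kernel $I$. Suppose we have a quasimap over the quotient and a lift of its image. Near $z$, lift $u$ and $v$ compatibly with both. Then replace $v$ by
\[
v-\Delta^{-1}\operatorname{adj}(\partial P/\partial v)\cdot P.
\]
This changes $v$ by a multiple of $\varpi^2I$ and achieves $P=0$. The result lies on $X$, since it does so on the punctured disc. Away from $\Sigma$, local lifts exist because $X$ is smooth. The local lifts form a torsor under a sheaf which contains $g^*T_X(-A-C\sum(b_z+\deg A_z)z)\otimes I$ with finite colength. Its $H^1$ vanishes, so a global lift exists.
\end{proof}

The same proof applies to quasimaps on the fibers of $\cP\to\bA^1_s$, near a quasimap with bubble $G$ at $0$. It gives a smooth map to $\bA^1_s$ times the same local models. The center of the blow-up defining $\widetilde\cN$ is smooth over these models, so the conclusion survives that blow-up.

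\subsection{Breaking}
Fix $d_0\gg0$, an anchor, $\kappa$ and $h$. We consider constraints $\gamma$ which contain the anchor and a fixed constraint at $0$. Define the \emph{size} of $(d,\gamma)$ to be $|d-d_0|+\deg A-k$. Let $C_1$ be large in terms of $e$.

\begin{prop}\label{p:van}
If $(d,\gamma)$ has size at most $\epsilon_0d_0-C_1(i+1)$, then $E_i(d,\gamma)=0$.
\end{prop}

\begin{proof}
We use induction on $i$, the case $i<0$ being trivial. By Proposition \ref{p:anchor}, in every space below the points which are not flexible have codimension at least $\epsilon_0d_0>i+1$. After removing them, evaluation at a few more points or on the jets used below is smooth. So by induction Lemma \ref{l:coinv} and Proposition \ref{p:nil} apply whenever the size exceeds the stated bound by at most $18e$. For such $(d,\gamma)$ we will prove
\begin{equation}\label{e:gen}
E_i(d,\gamma)=\sum_{b=4}^6\Theta_b\,E_i(d-b,\gamma),
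\end{equation}
where $\Theta_b=\Theta_{B_b}$ and terms with $\iota\nmid b$ are omitted.

This suffices. By Proposition \ref{p:nil}, the $\Theta_b$ commute and
\[
\Theta_b^{\,e}=\bigl(\Theta_\beta^{\kappa+1}\bigr)^b=0.
\]
Applying \eqref{e:gen} $3e$ times therefore gives $E_i(d,\gamma)=0$.

\textbf{Step 1: two points collide.}
Choose $(x',x'')\in X^2$ generic over all the data. Let $\gamma_\tau$ be $\gamma$ together with $a\mapsto x'$ and $a+\tau\mapsto x''$, over an algebraic closure of $\Omega((\tau))$. By Lemma \ref{l:coinv}, $E_i(d,\gamma_\tau)$ surjects onto $E_i(d,\gamma)$.

Let $\widetilde\cN$ be the family defining $E_i(d,\gamma_\tau)$, of relative dimension $n$ over $\bA^1_s$. Embed it in the corresponding family of quasimaps. For $s\neq0$ we use $Q_{d+e}$. For $s=0$ we allow zeros only on the main component away from $0$, and we delete the closure of the nonflexible quasimaps of graphs through the anchor. Let $\Psi$ be the nearby cycles at $\tau=0$ of the constant sheaf on $\widetilde\cN$, extended by zero.

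Since $\epsilon_0$ is much smaller than $\eta$, Lemma \ref{l:local} applies at flexible points. Over $s\neq0$ the family is constant. So the formation of $\Psi$ commutes with restriction to each value of $s$ and with tensoring by $s^*\cL$. On each fiber, semiperversity of nearby cycles \cite[4.4.2]{BBD} gives
\begin{equation}\label{e:perv}
\dim\operatorname{supp}\cH^c(\Psi)\leq n-c.
\end{equation}
Thus a locus of dimension at most $n-r$ contributes to $H^{2n-j}_c(\Psi)$ only for $j\geq r$. In particular the nonflexible points can be ignored.

At a flexible quasimap with a zero at some $z\neq a$, the stalk of $\Psi$ vanishes. Indeed, by Lemma \ref{l:local} our sheaf is a smooth pullback of an external product. Its factor on $\Lambda_z$ does not depend on $\tau$ and has zero stalk there. The same argument on $Q_d$ accounts for the omitted quasimaps with a zero at $0$. Since $Q_d$ and $Q_{d+e}$ are proper, we conclude that
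\[
E_i(d,\gamma_\tau)=H_c^{2n+1-i}\bigl(s^*\cL\otimes\Psi(n)\bigr).
\]
Moreover only the loci $S_b$ contribute, where $S_b$ consists of the flexible quasimaps with a single bubble, of degree $b$, over $a$. Passing to the main component identifies $S_b$ with an open subset of the family defining $E_i(d-b,\gamma)$. It has relative dimension $n+6-b$.

\textbf{Step 2: the small strata.}
By \eqref{e:perv} we need only consider $b\leq i+6$. The locus $S_b$ maps smoothly to the space $J$ of jets at $a$ of order $C(b+2)$. By Lemma \ref{l:local} we can partition its image into smooth irreducible strata $T$, over each of which $\Psi$ is pulled back from a complex on $T$ with lisse cohomology sheaves.

Suppose that the preimage of $T$ has relative dimension $n-r$. Then
\[
r=\operatorname{codim}T+b-6,
\]
and by \eqref{e:perv} these cohomology sheaves lie in degrees $0\leq c\leq r$. In the Leray spectral sequence, the contribution of $T$ to $E_i$ is built from the groups $E_j(d-b,\gamma')$ with
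\[
j\leq i-2r+c\leq i-r,
\]
where $\gamma'$ is $\gamma$ together with a jet in $T$. Suppose $r\geq1$. Then $b\leq7r$, so the size has grown by at most $18e+Cr\leq C_1r$. These groups therefore vanish by induction.

If $r=0$, then $b\leq6$ and the image of $T$ in $X$ has dimension at least $b-3$. So this image is not contained in the set $Y_b$ of Lemma \ref{l:low}(3). Let $O$ be the union over $b\leq6$ of the loci $\{F\in S_b:g(a)\notin Y_b\}$. Choosing the strata compatibly with $Y_b$, we see that the complement of $O$ contributes nothing to $E_i$.

\textbf{Step 3: the large strata.}
Take the closure of our family in the space of graphs with two marked points. It is proper over the space of quasimaps. By Lemma \ref{l:low}(3), a point over $O$ consists of the main component and one very free bubble carrying both marked points. Near such a point, the closure is the space of constrained maps from the fibers of the blow-up of $\bP^1\times\bA^1_\tau$ at $(a,0)$. This space is smooth over the $\tau$-line.

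It follows that $O$ is open in the support of $\Psi$, and that $\Psi|_O$ is the direct image of the constant sheaf from the special fiber of this smooth family. By Step 2, the groups $E_i$ of these special fibers surject onto $E_i(d,\gamma_\tau)$, and the map is specialization. Now forget $x'$ and $x''$. The resulting surjection onto $E_i(d,\gamma)$ factors through the gluing maps on $E_i(M_{d-b}(\gamma)\times_XB_b)$ for $b=4,5,6$. This proves \eqref{e:gen}.
\end{proof}

\subsection{Removing the anchor}
Fix $A$ and let $d\gg0$. By Theorem \ref{t:dich}, the open sets $\{\mu\geq\lambda\}$ of $M_d(\gamma)$ with $d/10\leq\lambda\leq(1/3-\eta/8)d$ have the same homology in a range linear in $d$. Such an open set is defined by $H^1(f^*T_X(-A-A'))=0$ for an auxiliary divisor $A'$, and this condition is compatible with gluing. So the gluing maps act on the homology of $M_d^\flat(\gamma)$ in that range.

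\begin{theo}\label{t:sigma}
There is an $\epsilon_\kappa>0$ such that $\sigma:H_i(M_d^\flat(\gamma))\to H_i(M^\flat_{d+e}(\gamma))$ is bijective for $i\leq\epsilon_\kappa d$, provided that $d$ is large in terms of $\kappa$ and $\deg A$.
\end{theo}

\begin{proof}
Take $d_0=d$ and choose generic positions $a_1,\ldots,a_k$. Let $M\subset M_d(\gamma)$ be the open set where $H^1(f^*T_X(-A-\sum a_j))=0$. Evaluation $M\to X^k$ is smooth. A point of $X^k$ of codimension at most $\epsilon_0d$ is an anchor. By Proposition \ref{p:van}, $E_i$ of the fiber over it vanishes for $i\leq\epsilon_0d/(2C_1)$. In this range the sheaves $E_i$ on $X^k$ are thus supported in codimension greater than $\epsilon_0d$. So $E_i(M)=0$ in the same range, and we conclude by \eqref{e:les}.
\end{proof}

\section{Manin's Conjecture}\label{s:manin}

\subsection{Independence of the constraint}

\begin{proof}[Proof of Theorem \ref{t:stab}]
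Suppose first that $0$ is a reduced point of $A$. Gluing a curve $h\in B_\beta$ through $x$ and $y$ changes the prescribed value at $0$ from $x$ to $y$, and gluing its reverse changes it back. The resulting chain smooths to a double cover of $h$ with both marked points in one fiber. Such covers form a connected family, so either composite is a map $\sigma$ with $\kappa=1$. Hence gluing $h$ is bijective on $H_i$ for $i\leq\epsilon d$, where $\epsilon=\epsilon_1$. Fix $x$, and let $P$ be the variety of these $h$. The map $P\to X$ recording $y$ is smooth and surjective. Gluing in families gives morphisms of sheaves over $P$.

Write $\cH_i(d)$ for the homology sheaf on $\Mor(A,X)$. We first show that it is constant when $d$ is large in terms of $i$ and $A$. If $A$ is reduced, gluing at each of its points makes $\cH_i(d)$ constant on a smooth cover of $X^{\deg A}$. So it is lisse, and it is constant because $X$ is simply connected.

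In general, consider the map which forgets the higher jet at one point of $A$, of multiplicity $\kappa$. Gluing the curve $G$ at that point gives a map in the other direction, because the jet of $G$ at $z=1$ is constant. Both composites are maps $\sigma$. By Theorem \ref{t:sigma}, forgetting the jet is bijective on $H_i$ for large $d$. So $\cH_i(d)$ is pulled back from $\Mor(A_{\mathrm{red}},X)$, and it is constant.

Now let $i\leq\epsilon d$, and use the reduced point to write $\Mor(A,X)=X\times J$. Iterating $\sigma$ with $\kappa=1$ identifies $\cH_i(d)$ on $\{x\}\times J$ with a sheaf of arbitrarily large degree. So it is constant there. Gluing $h$ then shows that $\cH_i(d+\beta)$ becomes constant on $P\times J$. It is therefore lisse and constant along $J$. Since $X$ is proper and simply connected, it is constant. Finally, we have isomorphisms from degree $d$ to degrees $d+\beta$ and $d+\beta+\iota$. These connect any two admissible degrees.
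\end{proof}

\subsection{Counting}

\begin{lemm}\label{l:betti}
For $d$ large in terms of $\deg A$, the compactly supported Betti numbers of $M_d^\flat(\gamma)$ have sum at most $C^d$. Moreover, the nonexceptional maps of degree $d$ over $\bF_q$ and the maps with $\mu\geq d/5$ differ by at most $C^dq^{(1-\delta)d}$ elements.
\end{lemm}

\begin{proof}
By \cite{WZ}, a subvariety of $\bA^n$ defined by equations of degree at most $D$ has total compactly supported Betti number at most $3(24D+12)^n$. Partition $X$ into affine pieces on which $T_X$ is trivial and some coordinate is invertible. Partition $M_d^\flat(\gamma)$ according to the piece containing $f(\infty)$, and normalize $F$ using that coordinate.

Having no common zero means that $\sum F_jG_j=1$ for some polynomials $G_j$ of degree less than $md$. For an integer $\lambda$, the inequality $\mu(f)\geq\lambda$ means that three sections of $f^*T_X(-\lambda)$ restrict to the given frame at $\infty$. Since $T_X$ is the kernel of a map between sums of line bundles, these sections are tuples of polynomials satisfying equations of bounded degree. The choices of $G_j$ and of the sections form an affine bundle over each piece. Its total space is defined by equations of bounded degree in $O(d)$ variables. This proves the first claim.

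Consider the maps meeting $U$ with $\mu<d/5$. By Theorem \ref{t:dich}, a component of this locus of dimension at least $(1-\delta)d$ is generically exceptional. It is then entirely exceptional, since lifts to the normalization of $X$ in $\mathcal C$ specialize. The exceptional maps with $\mu\geq d/5$ have dimension less than $(1-\delta)d$. Each of these loci is given, up to open conditions, by the equations of $Z$, by the existence of a lift, or by the existence of a nonzero section of a twist of $f^*\Omega_X$. These are again systems of bounded degree in $O(d)$ variables. By B\'ezout's inequality their components have total degree at most $C^d$, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:betti} we may count points of $M_d^\flat(\gamma)$, as $q\geq p_0$ is large compared with $C$. For $M$ smooth of dimension $n$, the trace formula reads
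\[
\#M(\bF_q)=q^n\sum_i(-1)^i\operatorname{Tr}(\mathrm{Frob}\mid H_i(M)).
\]
By Deligne's theorem the eigenvalues on $H_i$ have absolute value at most $q^{-i/2}$. So for $M=M^\flat_d(\gamma)$, the terms with $i>\epsilon d$ contribute at most $C^dq^{d+3-\epsilon d/2}$. This is a power saving.

First let $A$ be a rational point. By Theorem \ref{t:stab}, for $i\leq\epsilon d$ the Frobenius module $V_i=H_i(M^\flat_d(\gamma))$ does not depend on $\gamma\in X(\bF_q)$. It does not depend on $d$ either, since by Lang--Weil the gluing curves in $B_\beta$ and $B_{\beta+\iota}$ can be chosen over $\bF_q$. Computing in the least admissible degree gives $\dim V_i\leq C^{i+1}$.

For one large degree $d$, spreading out shows that $B_d$ is irreducible. Its generic member is not exceptional by Lemma \ref{l:exc}, so it has $\mu\geq d/5$ by Theorem \ref{t:dich}. Hence the union of the $M_d^\flat(\gamma)$ is irreducible. Since $\cH_0(d)$ is constant, $V_0=\bQ_\ell$. Therefore
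\[
c=\frac{\#X(\bF_q)}{q^3}\sum_{i\geq0}(-1)^i\operatorname{Tr}(\mathrm{Frob}\mid V_i)
\]
converges geometrically and equals $1+O(q^{-1/2})$. Summing over $\gamma\in X(\bF_q)$ gives the first formula, after decreasing $\delta$.

Suppose next that $A$ has a reduced closed point. By Theorem \ref{t:stab}, the numbers $\#M_d^\flat(\gamma)(\bF_q)$ for $\gamma\in X(A)$ agree up to the error term. Their sum is given by the first formula, and the second formula follows. For arbitrary $A$, add a reduced closed point and sum over the values there.
\end{proof}

\section{Examples}\label{s:ex}

\begin{exam}
If $\iota\geq2$, there are no lines. If $\iota=1$ and $(-K_X)^3\geq6$, the anticanonical model of $X$ is cut out by quadrics and cubics \cite{IP}. A cone of lines would lie in the embedded tangent space $\bP^3$ at its vertex, so it would have degree at most $3$. But the degree of every surface in $X$ is a multiple of $(-K_X)^3$. Thus the hypothesis of Theorem \ref{t:main} holds for every member of these $15$ families.
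\end{exam}

\begin{exam}
On a smooth quartic threefold, a cone of lines is a hyperplane section. Let $S$ be the space over $\bZ$ of smooth quartics with no conical hyperplane section, which is open and dense. We obtain an absolute constant $p_0$ such that Theorem \ref{t:main} holds for every such quartic over every finite field of characteristic at least $p_0$. For even $d$, the covers of conics form a family of dimension $d+3$, and for all $d$ the covers of lines have dimension $2d+2$. Both lie in $\mathcal Z$.

The Fermat quartic contains cones of lines and is not covered. Lemma \ref{l:low}(2) fails at their vertices.
\end{exam}

\begin{thebibliography}{DLTT}
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Ber]{Ber} D. Beraldo, \emph{Stability for holomorphic spheres in rationally connected varieties}, arXiv:2612.51002.
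\bibitem[BJ]{BJ} A. Burke, E. Jovinelly, \emph{Geometric Manin's Conjecture for Fano 3-folds}, arXiv:2209.05517.
\bibitem[BLRT]{BLRT} R. Beheshti, B. Lehmann, E. Riedl, S. Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, arXiv:2010.06795.
\bibitem[Bou]{Bou} D. Bourqui, \emph{Fonction z\^eta des hauteurs des vari\'et\'es toriques non d\'eploy\'ees}, Mem. Amer. Math. Soc. 211 (2011).
\bibitem[BV]{BV} T. Browning, P. Vishe, \emph{Rational points on cubic hypersurfaces over $\bF_q(t)$}, arXiv:1502.00772.
\bibitem[DLTT]{DLTT} R. Das, B. Lehmann, S. Tanimoto, P. Tosteson, \emph{Homological stability and Manin's conjecture}, preprint (2025).
\bibitem[Dri]{Dri} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.
\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh, C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
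\bibitem[IP]{IP} V. Iskovskikh, Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.
\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann, E. Riedl, \emph{Optimal bounds in Bend-and-Break}, preprint (2025).
\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[LRT]{LRT} B. Lehmann, E. Riedl, S. Tanimoto, \emph{Non-free curves on Fano varieties}, arXiv:2304.05438.
\bibitem[LT]{LT} B. Lehmann, S. Tanimoto, \emph{Geometric Manin's conjecture in characteristic $p$}, arXiv:2601.09227.
\bibitem[Pey]{Pey} E. Peyre, \emph{Points de hauteur born\'ee sur les vari\'et\'es de drapeaux en caract\'eristique finie}, Acta Arith. 152 (2012).
\bibitem[Ser]{Ser} J.-P. Serre, \emph{Topics in Galois theory}, 2nd ed., A K Peters, 2008.
\bibitem[Tan]{Tan} S. Tanimoto, \emph{On Manin's conjecture for quartic del Pezzo fibrations}, arXiv:2608.28471.
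\bibitem[WZ]{WZ} D. Wan, D. Zhang, \emph{Betti number bounds for varieties and exponential sums}, arXiv:2501.12623.
\end{thebibliography}

\end{document}
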